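\documentclass[3p,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\PP}{\mathrm{P}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\begin{frontmatter}
\title{\bf Honest confidence sets beyond the $L^2$-norm:\\ even moments determine the optimal size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to logarithmic factors, how small an honest confidence set for a Gaussian mean can be. The model may be any convex set, and the loss any norm, that is invariant under permutations and sign changes of the coordinates. The optimal size depends on the true parameter only through its truncated even power sums, and one confidence set attains it for all parameters and all such norms at once. In the signal-in-white-noise model this gives the optimal honest rate for every $L^p$-loss over every scale of Besov balls $B^\beta_{r,\infty}$, $1\le p,r<\infty$, together with explicit necessary and sufficient conditions for adaptation. The window $[D,2D]$ known from the $L^2$-theory turns out to be special. If $r=p$ and $p$ is not an even integer, then below an explicit regularity adaptation fails by a power of $n$, however close the two classes are. For $p=r=1$ a set that is honest at regularity $D$ can adapt to $\beta>D$, up to logarithms, if and only if $1/2\le\beta\le2D$.
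\end{abstract}
\end{frontmatter}

\section{Introduction}

An adaptive estimator is more accurate when the truth is simple, but the data need not reveal that this has happened. The extent to which they do limits every method of uncertainty quantification, Bayesian or frequentist. We study this limit in the signal-in-white-noise model, written in a wavelet basis as
\begin{align}
X_{j,i}=\theta_{j,i}+\frac1{\sqrt n}Z_{j,i},\qquad j=0,1,\dots,\quad i=1,\dots,2^j,\label{model}
\end{align}
with independent standard normal variables $Z_{j,i}$. Given nested classes $\Theta^\beta\subset\Theta^D$, $\beta\ge D$, a confidence set $C_n$ is \emph{honest} at level $1-\gamma$ if
\begin{align}
\liminf_{n\to\infty}\inf_{\theta\in\Theta^D}\PP_\theta(\theta\in C_n)\ge1-\gamma.\label{honest}
\end{align}
It \emph{adapts} to $\beta$ if, with high probability and uniformly over $\Theta^\beta$, its diameter is of the order of the minimax rate of estimation over $\Theta^\beta$.

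Two losses are well understood. For the supremum norm no adaptation is possible \cite{Low,HN}. For the $L^2$-norm and Sobolev balls it is possible exactly for $\beta\le2D$ \cite{JL,RV,CL06,BN}; the finite-dimensional counterpart goes back to \cite{Li,Baraud}. Szab\'o, van der Vaart and van Zanten \cite{SVZ} asked whether Bayesian methods reach this limit. They proved that the marginal likelihood empirical Bayes and the hierarchical Bayes credible balls, based on a scale of Gaussian priors, do not, and that a method based on estimating the quadratic risk does. Recent work extends the $L^2$-theory to other observation schemes \cite{AL,KR}. In their rejoinder \cite{Rej} to the discussion of \cite{SVZ2}, the same authors point to other norms as a direction to be worked out. The main result in that direction is due to Carpentier \cite{Car}, who found the window $\beta\le Dp/(p-1)$ for the $L^p$-loss, $2\le p<\infty$, over classes with the same index $p$.

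In all these results the optimal size is the larger of two rates: the rate of estimation over the small class, and the rate of testing a \emph{single point} against the large class. The latter has an extensive theory \cite{IS,LS,JP}. The testing problem that actually underlies confidence sets has the whole small class as its null hypothesis. To our knowledge its rate has not been determined for general norms and classes, so that the limit against which a credible set should be judged has been unknown.

In this article we determine this limit for all convex models and all norms that are invariant under permutations and sign changes. Consider a vector of $m$ means observed in standard Gaussian noise. We show that, when the truth is $y$, an honest set cannot resolve a signal $x$ of the model with $\max_i|x_i|\le1$ and
\[
\sum_{i=1}^mx_i^q\le\sqrt m+\sum_{i=1}^m(|y_i|\wedge1)^q\qquad\text{for all }q=2,4,6,\dots,
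\]
and that nothing else stands in the way. Both statements hold up to powers of $\log m$ (Theorem~\ref{thm:main}). The confidence set that proves the second statement does not depend on the loss.

Applying this to each resolution level of \eqref{model} gives the optimal honest rate for the $L^p$-loss over Besov balls with any integrability index (Theorem~\ref{thm:besov}). It also gives the exact region in which adaptation is possible, and in the interior of this region no logarithm is lost (Theorem~\ref{thm:adapt}). The maximum of the two classical rates is in general too small by a power of $n$. The reason is that a few moderately large coefficients, which a smooth signal is allowed to have, can mask many small coefficients of a rough signal.

Several of our tools are known. Estimating the error of a preliminary estimator from a second sample is the method of \cite{RV}. The special role of even exponents was discovered by Lepski, Nemirovski and Spokoiny \cite{LNS} in the estimation of $L^p$-norms. Hermite polynomials and priors with matching moments are standard in that area \cite{CL11,WY}. Masking is known from tolerant testing, where the null hypothesis is a small ball in the norm that also measures the separation: see \cite{CJKL} for discrete distributions in $\ell^1$, and \cite{KMWB} for $\ell^p$-norms in Gaussian models. What we add is a criterion valid for arbitrary truths, models and norms, a construction of matching priors that shows it to be sharp, and the resulting phase diagram.

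Section~\ref{sec:main} contains the results and Section~\ref{sec:ex} works out examples. The three theorems are proved in Sections~\ref{sec:p1}--\ref{sec:p3}, with the help of three lemmas collected in Section~\ref{sec:app}.

\subsection{Notation}
For $x\in\RR^m$ let $x_1^*\ge\dots\ge x_m^*$ be the ordered absolute values of the coordinates, and put $\bar x_i=x_i^*\wedge1$. We write $x\preceq y$ if $x_i^*\le y_i^*$ for all $i$. The vector $1_N$ has $N$ ones followed by zeros, and $\|\cdot\|_p$ is the $\ell^p$-norm. A set or a norm on $\RR^m$ is called \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. If $x\preceq y$, then $x$ is a convex combination of signed permutations of $y$. Hence $\|x\|\le\|y\|$ for every symmetric norm, and $x$ belongs to every symmetric convex set that contains $y$. We write $a\lesssim b$ if $a/b$ is bounded, and $a\asymp b$ if also $b\lesssim a$. Confidence sets may be randomized; coverage events and diameters are assumed to be measurable.

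\section{Main results}\label{sec:main}

\subsection{Symmetric models}
Let $X\sim N(\theta,I_m)$, where $\theta$ belongs to a symmetric convex set $\Theta\subset\RR^m$. For $y\in\Theta$ define the set of signals \emph{hidden} by $y$,
\begin{align}
\cH(y)=\Big\{x\in\Theta:\ \|x\|_\infty\le1,\ \ \sum_ix_i^q\le\sqrt m+\sum_i\bar y_i^{\,q}\ \text{ for }q=2,4,6,\dots\Big\}.\label{hidden}
\end{align}
For a symmetric norm $\|\cdot\|$ put $H(y)=\sup\{\|x\|:x\in\cH(y)\}$.

We construct a confidence set as follows. Fix an integer $L\ge10\vee\log_2m$. Adding to $X$, and subtracting from it, an independent standard normal vector gives two independent $N(\theta,2I_m)$-vectors $X'$ and $X''$. Let $h_q(z)=\EE(z+\sqrt{-2}\,\eta)^q$, with $\eta$ standard normal, be the Hermite polynomial for variance $2$. For $\tau\in\{1,2,\dots,2L\}$ and $q\in\{2,4,\dots,2L\}$ set
\[
\hat\theta_i^\tau=X_i'\,1\{|X_i'|>\tau\},\qquad S_{\tau,q}=\sum_{i=1}^mh_q(X_i''-\hat\theta_i^\tau).
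\]
The statistic $S_{\tau,q}$ estimates the $q$th power of the $\ell^q$-error of $\hat\theta^\tau$. Our confidence set is
\begin{align}
\hat C=\Big\{\theta\in\Theta:\ \|\theta-X'\|_\infty\le L,\ \ \|\theta-\hat\theta^\tau\|_q^q\le S_{\tau,q}+\sqrt m\,(6L^2)^q\ \text{ for all }\tau,q\Big\}.\label{Chat}
\end{align}

\begin{theorem}\label{thm:main}
Let $\Theta\subset\RR^m$ be symmetric and convex.
\begin{enumerate}
\item[(i)] For every $\theta\in\Theta$, with $\PP_\theta$-probability at least $1-3/L^2$, we have $\theta\in\hat C$ and
\[
\diam(\hat C)\le18L^2H(\theta)\qquad\text{for every symmetric norm.}
\]
\item[(ii)] Suppose that $L\le m$, and let $C$ be any confidence set with $\PP_\theta(\theta\in C)\ge1-\gamma$ for all $\theta\in\Theta$. Then for every $y\in\Theta$ and every symmetric norm
\[
\sup_{\theta\preceq y}\PP_\theta\Big(\diam(C)\ge\frac{H(y)}{128L^5}\Big)\ge1-2\gamma-\frac{c_0}L,
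\]
where $c_0$ is a universal constant.
\end{enumerate}
\end{theorem}
\begin{proof}See Section~\ref{sec:p1}.\end{proof}

Take $L\asymp\log m$, and let $\Theta_0\subset\Theta$ be any submodel, convex or not, that contains with $y$ every $\theta\preceq y$. The theorem shows that the smallest diameter that an honest set can guarantee over $\Theta_0$ is $\sup_{y\in\Theta_0}H(y)$, up to powers of $\log m$. The single set $\hat C$ attains this for all such $\Theta_0$ and all symmetric norms.

\subsection{Besov balls and the $L^p$-loss}
We return to \eqref{model}. Write $\theta_j=(\theta_{j,i})_i$ and $|\theta_j|_r=2^{j(1/2-1/r)}\|\theta_j\|_r$. Fix $1\le p,r<\infty$, $M>0$ and $D>0$ such that
\[
D':=D-(1/r-1/p)_+>0.
\]
For $\beta\ge D$ consider the Besov ball
\[
\Theta^\beta=\{\theta:\ |\theta_j|_r\le M2^{-j\beta}\text{ for all }j\}.
\]
The loss may be any norm that satisfies
\begin{align}
\sup_j|\theta_j|_p\lesssim\|\theta\|\lesssim\sum_j|\theta_j|_p.\label{loss}
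\end{align}
For the usual periodic wavelet bases the $L^p$-norm of the function with coefficients $\theta$ has this property \cite[Chapter 4]{GN}. The minimax rate of estimation over $\Theta^\beta$ is $n^{-\rho_*(\beta)}$, with an additional logarithmic factor in the second case below \cite{DJKP}:
\[
\rho_*(\beta)=\begin{cases}\dfrac{\beta}{2\beta+1},&\text{if }(2\beta+1)r>p,\\[3mm]
\dfrac12-\dfrac{1/2-1/p}{2\beta+1-2/r},&\text{otherwise.}\end{cases}
\]

Consider a signal that lives on a level with $n^u$ coefficients, a fraction $n^{-W}$ of which have size $n^{-T}/\sqrt n$. Its norm is of the order $n^{-e(u,W,T)}$, where
\[
e(u,W,T)=\frac{1-u}2+\frac Wp+T.
\]
We call a triple $(u,W,T)\in[0,\infty)^3$ \emph{feasible} if $W\le u$ and
\begin{align}
W/r+T&\ge\tfrac12\big((2D+1)u-1\big),\label{F1}\\
W+qT&\ge\tfrac12\min\big\{(q\wedge r)\big((2\beta+1)u-1\big),\ u\big\},\qquad q=2,4,6,\dots.\label{F2}
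\end{align}
The first inequality places the signal in $\Theta^D$, and the second says that some member of $\Theta^\beta$ hides it. Define
\begin{align}
\rho(\beta)=\min\{e(u,W,T):\ (u,W,T)\text{ feasible}\}.\label{rho}
\end{align}
The triple $(1/(2\beta+1),0,0)$ is feasible, so $\rho(\beta)\le\beta/(2\beta+1)$. By \eqref{F1} and $W\le u$ we have $e\ge D'u$. The sublevel sets of $e$ in the feasible set are therefore compact, and the minimum is attained.

Let $J=\lceil(\log_2n)/D'\rceil$ and $L=J\vee10$. For $j\le J$ let $\hat C_j$ be the set \eqref{Chat} computed from $\sqrt nX_j$ for the model $K_j=\{\sqrt n\theta_j:\theta\in\Theta^D\}$, and put
\[
\hat C_n=\{\theta\in\Theta^D:\ \sqrt n\theta_j\in\hat C_j\text{ for all }j\le J\}.
\]

\begin{theorem}\label{thm:besov}
We have $\inf_{\theta\in\Theta^D}\PP_\theta(\theta\in\hat C_n)\to1$. Furthermore, for every $\beta\ge D$ there are constants $A,c>0$ such that
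\begin{align}
\inf_{\theta\in\Theta^\beta}\PP_\theta\big(\diam(\hat C_n)\le An^{-\rho(\beta)}(\log n)^4\big)\to1,\label{upper}
\end{align}
while every sequence $C_n$ that satisfies \eqref{honest} has
\begin{align}
\liminf_{n\to\infty}\sup_{\theta\in\Theta^\beta}\PP_\theta\big(\diam(C_n)\ge cn^{-\rho(\beta)}(\log n)^{-5}\big)\ge1-2\gamma.\label{lower}
\end{align}
\end{theorem}
\begin{proof}See Section~\ref{sec:p2}.\end{proof}

\subsection{When adaptation is possible}
Let $\beta>D$ and $b=2\beta+1$. Write $p=2k+2\lambda$ with $k$ an integer and $0\le\lambda<1$, and put
\[
\bar r=(1-\lambda)(2k\wedge r)+\lambda\big((2k+2)\wedge r\big).
\]
Thus $\bar r$ is the value at $p$ of the function $q\mapsto q\wedge r$, interpolated linearly between the even integers. For an integer $g\ge0$ with $2gb<p$ let $\ell_g$ be the affine function with $\ell_g(2g)=2gb$ and $\ell_g(p)=p$. Consider the conditions
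\begin{align}
b\,\bar r&\ge p,\tag{A}\\
b\,(1-1/p)&\le2D+1-1/r,\tag{B}\\
\ell_g(r)/r+2(\beta-D)\,\ell_g(2g+2)&\le b\qquad\text{for all $g\ge0$ with $2g\le r$ and $2gb<p$}.\tag{C}
\end{align}
For $g=0$ condition (C) reads $\beta\le2D$. This inequality and (B) come from testing a single point. Condition (A) and the cases $g\ge1$ of (C) come from masking.

\begin{theorem}\label{thm:adapt}
Let $\beta>D$.
\begin{enumerate}
\item[(i)] If (A), (B) and (C) hold, then $\rho(\beta)=\rho_*(\beta)=\beta/(2\beta+1)$. If one of them fails, then $\rho(\beta)<\rho_*(\beta)$.
\item[(ii)] If all inequalities in (A), (B) and (C) are strict, then for some constant $A$
\[
\inf_{\theta\in\Theta^\beta}\PP_\theta\big(\diam(\hat C_n)\le An^{-\beta/(2\beta+1)}\big)\to1.
\]
\end{enumerate}
\end{theorem}
\begin{proof}See Section~\ref{sec:p3}.\end{proof}

\begin{remark}
The lower bound uses only signals that live on one level. The results therefore also hold for Besov balls with any third index, and for Sobolev balls. For functions of $d$ variables the levels have about $2^{jd}$ coefficients, and the same proofs apply with $D/d$ and $\beta/d$ in place of $D$ and $\beta$.
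\end{remark}

\subsection{Discussion}
The lower bounds hold for all confidence sets, and in particular for credible sets. If one of (A)--(C) fails, then for every prior, every choice of the hyper-parameters and every blow-up factor, a credible set is either not honest at any level above $1/2$ or too large by a power of $n$. The remedy of \cite{SVZ}, estimation of the quadratic risk, has a counterpart for all symmetric losses: estimation of the risks of all even orders. We do not construct a prior whose credible sets attain these bounds.

Some other questions also remain. The logarithmic factors in Theorems~\ref{thm:main} and \ref{thm:besov} are not optimized, and the constants in \eqref{Chat} are too large for practical use. On the boundary of the region (A)--(C) we prove adaptation only up to a logarithmic factor. For $p=r=2$ it is known that no such factor is needed there \cite{RV,BN}.

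\section{Examples}\label{sec:ex}

\subsection{Unrestricted means}
Let $\Theta=\RR^m$, take the $\ell^p$-norm, and put $\mu_q=\sqrt m+\sum_i\bar y_i^{\,q}$, with $\mu_0=\sqrt m+m$. Then
\[
\tfrac12\,\mu_{2k}^{1-\lambda}\mu_{2k+2}^\lambda\le H(y)^p\le\mu_{2k}^{1-\lambda}\mu_{2k+2}^\lambda.
\]
The upper bound is H\"older's inequality. For the lower bound let $t^2=\mu_{2k+2}/\mu_{2k}$ and $\nu=\mu_{2k}t^{-2k}$. Since $q\mapsto\mu_q$ is log-convex, $\nu t^q\le\mu_q$ for all even $q\ge0$. In particular $1\le\nu\le2m$, and $t1_{\lceil\nu/2\rceil}\in\cH(y)$.

For $p=2$ we recover the familiar sum of $\sqrt m$ and the ideal risk $\sum_i(y_i^2\wedge1)$. For $p=1$ and a vector $y$ with $s$ nonzero coordinates, all at least one in absolute value, we obtain $H(y)^2\asymp m(\sqrt m+s)$. If $\sqrt m\ll s\ll m$, then $H(y)\asymp\sqrt{ms}$. This is much larger than the estimation error, which is $s$ up to a logarithm, and much larger than the detection radius $H(0)\asymp m^{3/4}$.

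\subsection{Losses with $p\le2$}
Here only $g=0$ occurs in (C), and $\bar r=p(r\wedge2)/2$. The conditions become
\[
\frac1r-\frac12\le\beta\le2D,\qquad(2\beta+1)\Big(1-\frac1p\Big)\le2D+1-\frac1r.
\]
For $p=r=1$ they reduce to $1/2\le\beta\le2D$. With $D=0.3$, for instance, an honest set can adapt to every $\beta\in(0.5,0.6)$, but to no $\beta\in(0.3,0.5)$. The regularities to which one can adapt thus need not form an interval that starts at $D$.

For $p=r=1$ it is optimal to take $W=0$ in \eqref{rho}. This leaves the minimum over $u$ of $\max\{Du,\ (1-u)/2+\min(bu-1,u)_+/4\}$, and gives
\[
\rho(\beta)=\frac{2D}{4D+1}\wedge\begin{cases}D/(4D+1-2\beta),&\text{if }\beta\le1/2,\\ \beta/(2\beta+1),&\text{if }\beta\ge1/2.\end{cases}
\]

\subsection{Classes with $r=p$}
Now (B) reads $p\le\beta/(\beta-D)$, and (C) reads $\ell_g(2g+2)\le\beta/(\beta-D)$. The latter follows from (B) if $2g+2\le p$. Hence (A)--(C) are equivalent to
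\[
\frac{\lambda(1-\lambda)}{p-2\lambda(1-\lambda)}\le\beta\le\frac{p\vee2}{(p\vee2)-1}\,D,
\]
together with, in the case $p>2$ and $\beta<\lambda/(2k)$,
\[
2k(1-\lambda)(2\beta+1)+\frac{\lambda\beta}{\beta-D}\ge p.
\]
For $p\ge2$ and $\beta\ge1/2$ this is the window of \cite{Car}. The lower threshold on $\beta$ vanishes if and only if $p$ is an even integer. It equals $1/p-1/2$ for $p\le2$, and $1/10$ for $p=3$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:p1}

\subsection{Proof of assertion (i)}
Write $\xi=X'-\theta$ and $v^\tau=\theta-\hat\theta^\tau$. Distinguishing whether or not $|X_i'|>\tau$, we find
\begin{align}
|v_i^\tau|\le\tau+|\xi_i|,\qquad\text{and}\qquad|v_i^\tau|\le|\theta_i|\wedge\frac{3\tau}2\quad\text{if }|\xi_i|\le\frac\tau2.\label{thr}
\end{align}
The event $\|\xi\|_\infty\le L$ fails with probability at most $2me^{-L^2/4}\le L^{-2}$. On this event $\|v^\tau\|_\infty\le3L$ for all $\tau$.

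Let $Z,\eta$ be independent standard normal variables. The law of $G=\sqrt2Z+\sqrt{-2}\,\eta$ is invariant under rotations of the complex plane, and $\EE|G|^{2q}=4^qq!\le(4q)^q$. Therefore, for real $v$,
\[
\EE h_q(v+\sqrt2Z)=\EE(v+G)^q=v^q,\qquad\EE h_q(v+\sqrt2Z)^2\le\EE|v+G|^{2q}\le(|v|+2\sqrt q)^{2q}.
\]
Given $X'$ with $\|\xi\|_\infty\le L$, the statistic $S_{\tau,q}$ thus has mean $\|v^\tau\|_q^q$ and standard deviation at most $\sqrt m(6L)^q$. We apply Chebyshev's inequality to each of the $2L^2$ pairs $(\tau,q)$. With probability at least $1-3/L^2$ we obtain $\|\xi\|_\infty\le L$ and
\[
\big|S_{\tau,q}-\|v^\tau\|_q^q\big|\le\sqrt m(6L^2)^q\qquad\text{for all }\tau,q.
\]
On this event $\theta\in\hat C$. Moreover, if $\theta',\theta''\in\hat C$ and $f=(\theta'-\theta'')/2$, then $f\in\Theta$, $\|f\|_\infty\le L$, and by convexity of $\|\cdot\|_q^q$
\begin{align}
\|f\|_q^q\le\|v^\tau\|_q^q+2\sqrt m(6L^2)^q\qquad\text{for all }\tau,q.\label{key}
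\end{align}

Choose $\tau=2L$. Then $|v_i^\tau|\le3L(|\theta_i|\wedge1)$ by \eqref{thr}. Consequently $x=f/(9L^2)$ satisfies the inequalities in \eqref{hidden}, with $y=\theta$, for $q\le2L$. For $q>2L$ they hold because $\|x\|_\infty\le1/2$ and $m2^{-q}\le1$. Hence $x\in\cH(\theta)$ and $\|\theta'-\theta''\|\le18L^2H(\theta)$.

\subsection{Proof of assertion (ii)}
We construct two priors that give almost the same law to the data. The first lives essentially on $\{\theta:\theta\preceq y\}$. The second lives essentially on $\Theta$, and under it $\theta$ cannot be estimated well. The constants in the $O$-terms below are universal. We may assume that $H(y)>0$.

\medskip\noindent\emph{Step 1: a flat hidden signal.}
Take $x\in\cH(y)$ with $\|x\|\ge H(y)/2$. By Lemma~\ref{lem:flat} there is a vector $t'1_{N'}\preceq x$ of norm at least $H(y)/(4L)$. Put $N=N'\vee L$ and $t=t'/L$. Since $N\le LN'$, the vector $t1_N$ is an average of $L$ vectors $\preceq t'1_{N'}$, and $Nt^q\le N't'^q$ for $q\ge2$. Thus
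\begin{align}
t1_N\in\cH(y),\qquad N\ge L,\qquad\|t1_N\|\ge H(y)/(4L^2).\label{flat}
\end{align}
Set $t_1=t/(2L)$, $t_2=t_1/L^2$, $\zeta=t_2^2$ and $w=N/(2m)$. By \eqref{hidden} and the second part of Lemma~\ref{lem:flat},
\begin{align}
Nt_1^q\le\sqrt m\vee\max_{1\le i\le m}i\,\bar y_i^{\,q},\qquad q=2,4,\dots.\label{dom}
\end{align}

\medskip\noindent\emph{Step 2: the priors.}
The priors are the products $\nu_0^m$ and $\nu_1^m$ of symmetric laws on $[-1/2,1/2]$. We specify these laws through the distribution of the square of a coordinate.

If $\bar y_N\ge t_2$, let $\nu_0=\nu_1$ give the square the value $\zeta$ with probability $w$, and the value $0$ otherwise. In the rest of this step assume that $\bar y_N<t_2$.

Let $g$ be the largest integer in $\{0,\dots,L\}$ such that either $g=0$, or there is an index $n_-$ for which $s_-=\bar y_{n_-}$ satisfies
\begin{align}
s_-<t_1,\qquad n_-s_-^{2g}\ge Nt_1^{2g}.\label{low}
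\end{align}
If $g\ge1$, then $n_->N$ and hence $0<s_-<t_2$. We distinguish two cases.
\begin{enumerate}
\item[(a)] Either $g=L$ or $Nt_1^{2g+2}\le\sqrt m$. In this case put $K=0$.
\item[(b)] Otherwise \eqref{dom} and the maximality of $g$ give an index $n_+$ for which $s_+=\bar y_{n_+}$ satisfies
\begin{align}
s_+\ge t_1,\qquad n_+s_+^{2g+2}\ge Nt_1^{2g+2}.\label{top}
\end{align}
In this case put $K=L$.
\end{enumerate}
Apply Lemma~\ref{lem:interp} with $z_-=s_-^2/4$ and $z_+=s_+^2/(2L)^2$. In case (b) we have $\zeta/z_+=4L^{-2}(t_1/s_+)^2<1$, as the lemma requires. It provides sets of nodes $V_-$ and $V_+$, and weights $c_v$. By \eqref{low} and \eqref{top}, whenever the respective set of nodes is not empty,
\begin{align}
N\sum_{v\in V_-}|c_v|&\le N\Big(\frac{22\zeta}{s_-^2}\Big)^g\le\frac{22}{L^4}\,n_-,\label{mass1}\\
N\sum_{v\in V_+}|c_v|&\le4N\Big(\frac{\zeta}{z_+}\Big)^{g+1}\le\frac{16}{L^2}\,(n_+\wedge N).\label{mass2}
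\end{align}
Under $\nu_0$ let the square take the value $v\in V_-\cup V_+$ with probability $w(c_v)_+$. Under $\nu_1$ let it take the value $v$ with probability $w(-c_v)_+$, and the value $\zeta$ with probability $w$. In both cases the remaining mass is put at $0$. This is possible, since by \eqref{mass1} and \eqref{mass2} the assigned mass is at most $1/2+17/L^2$.

\medskip\noindent\emph{Step 3: the supports.}
Call a coordinate \emph{special} if its square is $\zeta$. Under $\nu_1^m$ the number $N_1$ of special coordinates is binomial with mean $N/2$. Hence $N/4\le N_1\le N$ with probability $1-O(1/L)$. If $\bar y_N\ge t_2$, this already gives $\theta\preceq y$ under both priors.

Otherwise we apply Markov's inequality, with \eqref{mass1} and \eqref{mass2}. Under either prior the following hold with probability $1-O(1/L)$. In case (b), at most $n_+$ coordinates have their square in $V_+$. If $g\ge1$, at most $n_-$ coordinates have their square in $V_-\cup V_+$. Coordinates of the first kind are bounded by $s_+/2$, and those with square in $V_-$ by $s_-/2$. So the non-special part of $\theta$ is $\preceq y/2$, and the special part is $\preceq t1_N/2$. By convexity of $\Theta$ we conclude that in all cases
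\begin{align}
\nu_0^m(\theta\preceq y)=1-O(1/L),\qquad\nu_1^m(\Theta)=1-O(1/L).\label{supp}
\end{align}

\medskip\noindent\emph{Step 4: the laws of the data are close.}
We may assume that $\bar y_N<t_2$. For $l\ge1$ put
\[
\Delta_l=\int x^{2l}\,d(\nu_1-\nu_0)(x)=w\Big(\zeta^l-\sum_vc_vv^l\Big).
\]
By Lemma~\ref{lem:interp}, $\Delta_l=0$ for $l\le g+K$. In case (b) we use $|\Delta_l|\le4^{-l}$ for $l>L$ and obtain $m\sum_l\Delta_l^2\le8^{-L}$.

In case (a) we have $Nt_1^{2l}\le4^l\sqrt m$ for all $l>g$; for $g=L$ this follows from $N\le2^L$. If $g\ge1$, the first inequality in \eqref{mass1} and $s_-^2<\zeta$ give $\sum_v|c_v|v^l\le22^g\zeta^l$ for $l>g$. If $g=0$ this sum is empty. Hence
\[
|\Delta_l|\le2w(22\zeta)^l\le m^{-1/2}(88/L^4)^l,\qquad l>g.
\]
In both cases Lemma~\ref{lem:tv} shows that the marginal laws of $X$ under the two priors are at total variation distance $O(1/L)$.

\medskip\noindent\emph{Step 5: estimation is hard under $\nu_1^m$.}
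Let $\theta\sim\nu_1^m$, and let $\theta'$ be any randomized estimator. Condition on everything about $\theta$ except the signs of the special coordinates. Consider the auxiliary law under which the observations at these coordinates are pure noise. Under this law $\theta'$ is independent of the signs. By Hoeffding's inequality, the event that $\theta_i\theta_i'\le0$ for fewer than $N_1/4$ special coordinates then has probability at most $e^{-N_1/8}$.

The density of the true law relative to the auxiliary one has second moment $e^{N_1\zeta}$. By the Cauchy--Schwarz inequality the true probability of the event is at most $e^{N_1(\zeta/2-1/16)}\le e^{-N_1/20}$. So with probability $1-O(1/L)$ at least $N/16$ coordinates of $\theta-\theta'$ have absolute value at least $t_2$. In view of \eqref{flat} this implies
\begin{align}
\|\theta-\theta'\|\ge\frac{\|t_21_N\|}{16}\ge\frac{H(y)}{128L^5}.\label{far}
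\end{align}

\medskip\noindent\emph{Step 6: conclusion.}
Take for $\theta'$ a draw from the posterior under $\nu_1^m$, conditionally independent of $\theta$ and $C$ given $X$. Then $(\theta',C)$ has the same law as $(\theta,C)$. By the coverage of $C$ and \eqref{supp}, both $\theta$ and $\theta'$ belong to $C$ with probability at least $1-2\gamma-O(1/L)$. By \eqref{far}, the event $\diam(C)\ge H(y)/(128L^5)$ has probability at least $1-2\gamma-O(1/L)$ under the prior $\nu_1^m$. By Step 4 the same is true under $\nu_0^m$. The first part of \eqref{supp} completes the proof.

\section{Proof of Theorem~\ref{thm:besov}}\label{sec:p2}

For a level $j$ write $m=2^j$ and $a=\sqrt n\,m^{-\beta-1/2}$, and for $x\in\RR^m$ write $\langle x\rangle_q=m^{-1}\sum_i|x_i|^q$. If $x=\sqrt n\theta_j$, then $|\theta_j|_p=\sqrt{m/n}\,\langle x\rangle_p^{1/p}$. We compute $H$ for this norm and the model $K_j$. The condition $|\theta_j|_r\le M2^{-j\beta}$ is equivalent to $\langle x\rangle_r\le(Ma)^r$.

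\subsection{Coverage and assertion \eqref{upper}}
The events of Theorem~\ref{thm:main}(i) hold for all $j\le J$ with probability at least $1-3(J+1)/L^2\to1$. This proves the coverage.

Let $\theta\in\Theta^\beta$ and $y=\sqrt n\theta_j$. Then
\begin{align}
\langle\bar y\rangle_q\le(Ma)^{q\wedge r}.\label{mom}
\end{align}
For $q\le r$ this is Jensen's inequality, and for $q\ge r$ it follows from $\bar y_i\le1$. Suppose that $t1_N\in\cH(y)$ with $t>0$. Define $(u,W,T)$ by $m=n^u$, $N/m=n^{-W}$ and $t=2(M\vee1)n^{-T}$. Membership in $K_j$ gives \eqref{F1}. The inequalities in \eqref{hidden} and \eqref{mom} give $n^{-W-qT}\le m^{-1/2}\vee a^{q\wedge r}$, which is \eqref{F2}. So the triple is feasible, and the norm of $t1_N$ is $2(M\vee1)n^{-e(u,W,T)}$.

By Lemma~\ref{lem:flat} and Theorem~\ref{thm:main}(i) it follows that, on the events above,
\begin{align}
d_j:=\sup_{\theta',\theta''\in\hat C_n}|\theta_j'-\theta_j''|_p\lesssim L^3\sup\big\{n^{-e(u,W,T)}:\ (u,W,T)\text{ feasible},\ n^u=2^j\big\}\label{level}
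\end{align}
for $j\le J$. For $j>J$ we use $|\theta_j'|_p\le M2^{-jD'}$, which holds on $\Theta^D$, and obtain $\sum_{j>J}d_j\lesssim1/n$. Summing over the levels and using \eqref{loss} gives \eqref{upper}.

\subsection{Proof of assertion \eqref{lower}}
Let $(u,W,T)$ attain the minimum in \eqref{rho}. Then $u>0$, because $\rho(\beta)<1/2$. Choose $j$ such that $n^u\le m<2n^u$, and let $N=\lceil n^{u-W}\rceil$. Then $n^{-W}/2\le N/m\le2n^{-W}$.

Put $\bar a=a\wedge1$ and $c_1=1\wedge M/2$. Let $y$ have $\lfloor m\bar a^r\rfloor$ coordinates equal to $c_1$, and all others equal to $c_1\bar a$. Then $\langle y\rangle_r\le(Ma)^r$, and for all even $q$
\[
m^{-1/2}+\langle\bar y\rangle_q\ge c_1^q\big(\bar a^{q\wedge r}\vee m^{-1/2}\big).
\]
On the other hand, \eqref{F2} and $W,T\ge0$ imply
\[
(N/m)\,n^{-qT}\le c_2\big(\bar a^{q\wedge r}\vee m^{-1/2}\big),
\]
with $c_2\ge1$ depending only on $\beta$ and $r$. Together with \eqref{F1} this shows that $c_3n^{-T}1_N\in\cH(y)$ for a sufficiently small constant $c_3>0$. Hence $H(y)\gtrsim n^{-\rho(\beta)}$.

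Now restrict the parameter, and the set $C_n$, to signals that vanish outside level $j$. The observations at the other levels are then an external randomization. Apply Theorem~\ref{thm:main}(ii) with $L=\lceil\log_2m\rceil\asymp\log n$. Every vector $\preceq y$ corresponds to a member of $\Theta^\beta$, so \eqref{lower} follows from \eqref{loss}.

\section{Proof of Theorem~\ref{thm:adapt}}\label{sec:p3}

\subsection{Proof of assertion (i)}
Write $\delta=\beta-D>0$. Condition (B) is equivalent to
\begin{align}
p/r+2\delta p\le b.\label{B2}
\end{align}

First suppose that $br\le p$. Then \eqref{B2} fails. From $D>1/r-1/p$ and $(2D+1)r<p$ we get $(p-2)(1-r/p)>0$. So $p>2$ and $2D+1-2/r>0$. The triple with $u=W=1/(2D+1-2/r)$ and $T=0$ is feasible, and its value is $1/2-(1/2-1/p)u<\rho_*(\beta)$.

From now on let $br>p$, so that $\rho_*(\beta)=\beta/b$. For $u<1/b$ we have $e>\beta/b$, and for $u=1/b$ we have $e\ge\beta/b$. For $u>1/b$ put
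\[
s=\frac{u-1/b}2,\qquad\sigma=\frac u{2s},\qquad\ell(q)=\frac{W+qT}s.
\]
As $u$ ranges over $(1/b,\infty)$, $\sigma$ ranges over $(1,\infty)$. We have $e-\beta/b=s(\ell(p)/p-1)$. Feasibility means that $\ell$ is affine and nondecreasing, and that
\begin{align}
0\le\ell(0)\le2\sigma,\qquad\frac{\ell(r)}r+2\delta\sigma\ge b,\qquad\ell(q)\ge b(q\wedge r)\wedge\sigma\quad\text{for }q=2,4,\dots.\label{hom}
\end{align}

Suppose that one of the conditions fails. We exhibit a solution of \eqref{hom} with $\ell(p)<p$, which shows that $\rho(\beta)<\beta/b$.
\begin{itemize}
\item If (A) fails, let $\ell$ agree with $q\mapsto b(q\wedge r)$ at $2k$ and $2k+2$. By concavity $\ell$ dominates this function at all even $q\ge0$. Then \eqref{hom} holds for large $\sigma$, and $\ell(p)=b\bar r<p$.
\item If (B) fails, then $p>1$. Take $\sigma$ slightly smaller than $p$, and $\ell\equiv\sigma$.
\item If (C) fails for some $g$, take $\ell(2g)=2gb$, $\ell(p)$ slightly smaller than $p$, and $\sigma=\ell(2g+2)$. Then $\sigma>1$, and the slope of $\ell$ lies in $[0,b]$. So $\ell(q)\ge bq$ for $0\le q\le2g$ and $\ell(q)\ge\sigma$ for $q\ge2g+2$, and \eqref{hom} holds.
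\end{itemize}

Conversely, let $(\ell,\sigma)$ solve \eqref{hom}, and suppose that $\kappa=p-\ell(p)\ge0$. Let $g\ge0$ be the smallest integer with $\ell(2g+2)\ge\sigma$, and $g=\infty$ if there is none. Then $\ell(q)\ge b(q\wedge r)$ for all even $q$ with $0\le q\le2g$.

If $2g>r$, this inequality extends to all even $q$ by monotonicity. Interpolating between $2k$ and $2k+2$ gives
\begin{align}
p\ge b\bar r+\kappa.\label{alt1}
\end{align}

If $2g\le r$, put $\tilde\ell=\ell+\kappa$. Then $\tilde\ell(p)=p$, $\tilde\ell(2g)\ge2gb$ and
\begin{align}
\tilde\ell(r)/r+2\delta\,\tilde\ell(2g+2)\ge b+\kappa/r.\label{alt2}
\end{align}
Since $\tilde\ell(0)\ge0$, we have $\tilde\ell(q)\le q$ for $q\ge p$. As $b>1$, it follows that $2g<p$, and so $2gb\le\tilde\ell(2g)\le p$. Thus $\tilde\ell$ is a convex combination of the constant function $p$ and $\ell_g$; it is the constant function if $2gb=p$. The left side of \eqref{alt2} is linear in $\tilde\ell$. Hence the left side of \eqref{B2}, or that of (C) for this $g$, is at least $b+\kappa/r$.

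If (A)--(C) hold, then \eqref{alt1} and \eqref{alt2} force $\kappa=0$, so that $\rho(\beta)=\beta/b$. This proves (i). If they hold strictly, then $\kappa=0$ is excluded as well, and therefore
\begin{align}
e(u,W,T)>\beta/b\qquad\text{for every feasible triple with }u>1/b.\label{strict}
\end{align}

\subsection{Proof of assertion (ii)}
Let $m_0=n^{1/b}$, so that $n^{-\beta/b}=\sqrt{m_0/n}$ and $a=(m_0/m)^{b/2}$. Put $\eta=1/(2b^2r)$. By \eqref{strict} and compactness, $e$ is bounded away from $\beta/b$ on the feasible triples with $u\ge1/b+\eta$. In view of \eqref{level}, the levels with $m>m_0n^\eta$ contribute $o(n^{-\beta/b})$ to $\sum_jd_j$.

For the remaining levels we use \eqref{key} with a smaller threshold. Let $\bar a=a\wedge1$ and
\[
\tau=\big\lceil(1+32r\log(1/\bar a))^{1/2}\big\rceil,
\]
which is at most $2L$ for large $n$. Let $q\in\{2k,2k+2\}$, $q\ge2$. By \eqref{thr} and \eqref{mom},
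\[
\langle v^\tau\rangle_q\lesssim\tau^q\bar a^{q\wedge r}+\frac1m\sum_i|\xi_i|^q1\{|\xi_i|>\tau/2\}.
\]
The mean of the last term is bounded by a multiple of $e^{-\tau^2/32}\le\bar a^r$, by the Cauchy--Schwarz inequality. Its variance is $O(1/m)$. With probability $1-O(1/L)$ it therefore exceeds its mean by at most $L/\sqrt m$, simultaneously for all levels under consideration. So \eqref{key} gives
\begin{align}
\langle f\rangle_q\lesssim\tau^q\bar a^{q\wedge r}+L^{2q}m^{-1/2}\label{fine}
\end{align}
for every half-difference $f$ of two members of $\hat C_j$.

For $m\le m_0$ we have $\bar a=\tau=1$. Taking $q=2k+2>p$ in \eqref{fine} yields
\[
d_j\lesssim\sqrt{m/n}\,\big(1+L^2m^{-1/(2q)}\big).
\]
The sum of these bounds is $O(\sqrt{m_0/n})$.

For $m_0<m\le m_0n^\eta$ we have $a^r\ge n^{-1/(4b)}$ and $m^{-1/2}\le n^{-1/(2b)}$. The second term in \eqref{fine} is then negligible. H\"older's inequality gives
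\[
\langle f\rangle_p\le\langle f\rangle_{2k}^{1-\lambda}\langle f\rangle_{2k+2}^\lambda\lesssim\tau^pa^{\bar r},
\]
where $\langle f\rangle_0=1$. Hence
\[
d_j\lesssim\sqrt{\frac{m_0}n}\,\Big(1+\log\frac m{m_0}\Big)^{1/2}\Big(\frac{m_0}m\Big)^{(b\bar r/p-1)/2}.
\]
Since (A) is strict, the sum over these levels is also $O(\sqrt{m_0/n})$. The assertion now follows from \eqref{loss}.

\section{Appendix}\label{sec:app}

\begin{lemma}\label{lem:flat}
Let $L\ge1\vee\log_2m$ and $x\in\RR^m$. For every symmetric norm and every $q>0$,
\[
\|x\|\le2L\max_N\|x_N^*1_N\|,\qquad\sum_i|x_i|^q\le2L\max_NN(x_N^*)^q.
\]
\end{lemma}
\begin{proof}
Split $x^*$ into the blocks $\{N,\dots,2N-1\}$ for $N=1,2,4,\dots$. There are at most $L+1$ of them, and the block starting at $N$ is $\preceq x_N^*1_N$.
\end{proof}

\begin{lemma}\label{lem:interp}
Let $g,K\ge0$ be integers and $\zeta>0$. If $g\ge1$ let $0<z_-<\zeta$, and if $K\ge1$ let $z_+>\zeta$. Put
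\[
V_-=\{lz_-/g:1\le l\le g\},\qquad V_+=\{l^2z_+:1\le l\le K\}.
\]
There are real numbers $c_v$ such that $\zeta^l=\sum_{v\in V_-\cup V_+}c_vv^l$ for $1\le l\le g+K$, and
\[
\sum_{v\in V_-}|c_v|\le(2e\zeta/z_-)^g,\qquad\sum_{v\in V_+}|c_v|\le4(\zeta/z_+)^{g+1}.
\]
\end{lemma}
\begin{proof}
Let $c_v=\prod_{v'\ne v}(\zeta-v')/(v-v')$ be the Lagrange weights for the nodes $\{0\}\cup V_-\cup V_+$. They reproduce all polynomials of degree at most $g+K$ at the point $\zeta$.

Let $v=lz_-/g\in V_-$. The factors with $v'\in V_+$ lie in $[0,1]$, because $v<\zeta<v'$. The product of the other factors is at most $(g\zeta/z_-)^g/(l!\,(g-l)!)$ in absolute value. Summing over $l$ and using $g!\ge(g/e)^g$ gives the first bound.

Let $v=l^2z_+\in V_+$. Each of the $g+1$ factors with $v'<\zeta$ lies in $[0,\zeta/v]$. The product of the others is bounded in absolute value by
\[
\prod_{l'\ne l}\frac{l'^2}{|l'^2-l^2|}=\frac{2(K!)^2}{(K-l)!\,(K+l)!}\le2.
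\]
Summing over $l$ and using $\sum_ll^{-2}<2$ gives the second bound.
\end{proof}

The last lemma is a standard bound, see \cite{CL11,WY}; we include the short proof.

\begin{lemma}\label{lem:tv}
Let $\nu_0,\nu_1$ be symmetric laws on $[-1/2,1/2]$ and $\Delta_l=\int x^{2l}\,d(\nu_1-\nu_0)(x)$. If $m\sum_{l\ge1}\Delta_l^2\le\varepsilon^2\le1$, then the $m$-fold products of $\nu_0*N(0,1)$ and $\nu_1*N(0,1)$ are at total variation distance at most $\varepsilon$.
\end{lemma}
\begin{proof}
The density of $\nu_i*N(0,1)$ relative to $N(0,1)$ is $\psi_i(z)=\int e^{xz-x^2/2}\,d\nu_i(x)$. By symmetry $\psi_0\ge e^{-1/8}$. For a standard normal $Z$ we have $\EE\, e^{xZ-x^2/2}e^{x'Z-x'^2/2}=e^{xx'}$. Expanding the exponential gives $\EE(\psi_1-\psi_0)^2(Z)=\sum_l\Delta_l^2/(2l)!$. The $\chi^2$-divergence between the two mixtures is therefore at most $\varepsilon^2/m$, and that between their products is at most $e^{\varepsilon^2}-1\le2\varepsilon^2$. The total variation distance is at most half the square root of the $\chi^2$-divergence.
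\end{proof}

\end{document}
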